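\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\ddisc}{d^{\mathrm{disc}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tmin}{\theta_{\min}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Poi}{Poisson}
\DeclareMathOperator{\Ber}{Ber}
\newcommand{\step}[1]{\medskip\noindent\emph{\underline{#1}}}

\title{Cutoff and limit profiles for random transpositions\\ with arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the biased transposition shuffle, in which two positions are drawn independently with probabilities proportional to given weights and their cards are exchanged. Cutoff was known for equal weights and for decks split evenly between two weights. We solve the problem for all weights. Give each position an independent exponential clock whose rate is its weight. We prove that, once the expected number of clocks that have not rung is bounded, the deck is close in total variation to a uniform permutation fixing the corresponding positions. The error tends to zero uniformly in the weights. This determines the distance to equilibrium at every time and gives a necessary and sufficient condition for cutoff. The limit profile is of Poisson type for two weights and of Gumbel type for Zipf weights, while Sukhatme weights have no cutoff.
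\end{abstract}

\section{Introduction}

\subsection{Random transpositions with weights}

Let $V=\{1,\dots,n\}$ carry positive weights $\theta_1,\dots,\theta_n$, which are allowed to change with $n$ in any way. Write $\theta(B)=\sum_{i\in B}\theta_i$, $\Theta=\theta(V)$ and $\tmin=\min_i\theta_i$. In one step of the \textbf{biased transposition shuffle}, each of two hands independently draws a position, choosing $i$ with probability $\theta_i/\Theta$, and the cards in these positions are exchanged. Nothing happens if the two draws agree.

We mostly work in continuous time, with steps occurring at rate $\Theta/2$. Each pair $\{i,j\}$ is then swapped at rate $\theta_i\theta_j/\Theta$. Let $\sigma_t(x)$ be the position at time $t$ of the card that started at $x$. A position is \textbf{touched} when it is swapped with a different position, and $U_t$ is the set of positions still untouched at time $t$.

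\paragraph{Exponential clocks.}
The order in which the hands discover the positions is a weighted sample without replacement, so it follows the Luce model. Such an order is the ranking of independent exponential variables $E_1,\dots,E_n$ with rates $\theta_1,\dots,\theta_n$; see \cite{Gordon}. We set
\[
q_i(t):=\PP(E_i>t)=e^{-\theta_it},\qquad u(t):=\sum_{i=1}^n q_i(t).
\]
Borga, Chatterjee and Diaconis \cite{BCD} derive limit theorems for Luce permutations by passing to these independent clocks and, for inversions, by showing that the degenerate part of Hoeffding's decomposition is negligible. We use the same clocks in studying the mixing of the shuffle, a question not considered in \cite{BCD}. The clocks describe $U_t$, and our main estimate resembles their bound for inversions in that, on the touched positions, the degenerate components of all orders are negligible together.

\paragraph{Example.}
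Equal weights give the classical random transposition shuffle. Letting $\theta_1\to\infty$ gives the weighted star shuffle, in which position $j$ is swapped with position $1$ at rate $\theta_j$. Our estimates are uniform in the weights, so the continuous-time results include this limit.

\subsection{Convergence to equilibrium: cutoff and limit profiles}

The basic question about the model is:
\[
\text{\emph{How long does the deck take to mix, and how abruptly does it do so?}}
\]

\noindent\textbf{Notation.}
Let $\pi$ be the uniform law on the symmetric group $\mathcal S_n$. We write $d(t)$ for the total variation distance between the law of $\sigma_t$ and $\pi$, and $\ddisc(m)$ for the same distance after exactly $m$ steps. A sequence of shuffles has a \textbf{cutoff} at $t_n$ if $d((1-\varepsilon)t_n)\to1$ and $d((1+\varepsilon)t_n)\to0$ for every $\varepsilon\in(0,1)$. A nontrivial limit of $s\mapsto d(t_n+s w_n)$ is called a \textbf{limit profile}, with window $w_n$.

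\bigskip

\noindent\textbf{Equal weights.}
Diaconis and Shahshahani \cite{DS} proved cutoff after $\frac12n\log n$ steps, and Teyssier \cite{Teyssier} found the profile. Jain and Sawhney \cite{JS} showed that near this time the deck is close to a uniform permutation with a Poisson number of planted fixed points, and that it is mixed when the last card is first touched. For the star shuffle with equal rates, the profile is due to Nestoridi \cite{Nestoridi} and the hitting time theorem to Jain and Nestoridi \cite{JN}.

\bigskip

\noindent\textbf{Unequal weights.}
The closest earlier work concerns decks in which half of the weights equal $b<1$ and the others equal $2-b$. Cutoff after $\frac1{2b}n\log n$ steps was obtained by Bernstein, Bhatnagar and Pak \cite{BBP} with a marking scheme. Nestoridi and Yan \cite{NY} diagonalized this chain, proved cutoff with a window of order $n$, and found the limit law of the number of fixed points. See \cite{FN} for separation distance with two weights. These results use the large symmetry group of a deck with only two kinds of positions.

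For general weights the shuffle is an interchange process, so its spectral gap is that of a single card \cite{CLR}. The general mixing bounds for such processes \cite{AK,Alon} lose at least a constant factor, and the universality theorem of \cite{HKS} is about the exclusion process, whose particles are unlabelled. To our knowledge, cutoff was open even for general weights between $1$ and $2$, and the total variation profile was open even for two weights.

\subsection{An overview of the results}

We make no assumption on the weights.
\begin{itemize}
\item Theorem~\ref{thm:clock} approximates the law of $\sigma_t$ by a uniform permutation fixing $\{i:E_i>t\}$.
\item Theorem~\ref{thm:profile} computes $d(t)$ and $\ddisc(m)$ up to an error that vanishes uniformly in time and in the weights. Corollary~\ref{cor:cutoff} characterizes cutoff. Sections~\ref{sec:app1} and~\ref{sec:app2} work out examples.
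\item Section~\ref{sec:touched} contains the main estimate, and Section~\ref{sec:proof} deduces Theorem~\ref{thm:clock} from it.
\item Section~\ref{sec:final} lists some questions that remain.
\end{itemize}

\section{The clock approximation and its consequences}

We first state the results and illustrate them. In Section~\ref{sec:cons} we derive the profile and the cutoff criterion from the clock approximation.

\subsection{Statement of the main results}

Let $U_t^*:=\{i:E_i>t\}$. Given $U^*_t$, let $\sigma_t^*$ be uniform among the permutations that fix every point of $U_t^*$.

\begin{thm}[Clock approximation]\label{thm:clock}
For every $K\ge1$,
\[
\lim_{n\to\infty}\ \sup_{\theta,\,t\,:\,u(t)\le K}\ \dTV\big((U_t,\sigma_t),(U_t^*,\sigma_t^*)\big)=0.
\]
\end{thm}

The distance to equilibrium is then a distance between two product measures,
\[
D(t):=\dTV\Big(\bigotimes_{i=1}^n\Ber\Big(q_i(t)+\frac{1-q_i(t)}n\Big),\ \bigotimes_{i=1}^n\Ber\Big(\frac1n\Big)\Big).
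\]

\begin{thm}[Limit profile]\label{thm:profile}
As $n\to\infty$,
\[
\sup_\theta\,\sup_{t\ge0}\,|d(t)-D(t)|\to0
\qquad\text{and}\qquad
\sup_\theta\,\sup_{m\ge0}\,|\ddisc(m)-D(2m/\Theta)|\to0.
\]
\end{thm}

\begin{cor}[Cutoff criterion]\label{cor:cutoff}
Let $t_*$ solve $\sum_ie^{-\theta_it_*}=1$. Uniformly in the weights and in $s\ge0$,
\[
d(t_*+s/\tmin)\le e^{-s}+o(1),\qquad d(t_*-s/\tmin)\ge1-6e^{-s}-o(1),
\]
where the second bound is for $s\le\tmin t_*$. There is a cutoff if and only if $\tmin t_*\to\infty$, and it then occurs at $t_*$. The same criterion holds in discrete time, with cutoff after $\Theta t_*/2$ steps.
\end{cor}

The Dirichlet form of one card is $g\mapsto\min_c\sum_i\theta_i(g(i)-c)^2$. By \cite{CLR}, the spectral gap of the shuffle therefore lies between $\tmin$ and $\frac n{n-1}\tmin$. Thus, for this family, cutoff is equivalent to the relaxation time being negligible compared with the mixing time.

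\subsection{Application 1: two weights give a Poisson profile}\label{sec:app1}

Suppose that $\beta n+o(n)$ weights equal $b$ and the others are at least $a$, where $a>b>0$ and $\beta\in(0,1]$ are fixed. At $t=(\log n+s)/b$ we have $q_i(t)=e^{-s}/n$ on the first group, while the second group contributes $o(1)$ to $u(t)$. Hence
\[
d\Big(\frac{\log n+s}b\Big)\longrightarrow\dTV\big(\Poi(\beta+\beta e^{-s}),\Poi(\beta)\big).
\]
For $\beta=1$ this is Teyssier's profile. For $\beta=1/2$ it is the profile of the shuffle of \cite{BBP,NY}. The optimal test counts fixed points among the positions of weight $b$ only.

\subsection{Application 2: Gumbel profiles and absence of cutoff}\label{sec:app2}

Suppose that all but $o(1)$ of $u(t)$ comes from a set of $o(n)$ positions. Under the second product measure this set contains no success with high probability, so
\[
d(t)=1-\prod_{i}\big(1-q_i(t)\big)+o(1).
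\]
For the Zipf weights $\theta_i=(n/i)^\beta$ with $\beta>0$, and for the bounded weights $\theta_i=1+\beta i/n$, we have $u(t)\sim ne^{-t}/(\beta t)$ when $t\sim\log n$. In both cases
\[
d(\log n-\log\log n+s)\longrightarrow1-\exp(-e^{-s}/\beta).
\]
For the Sukhatme weights $\theta_i=n-i+1$, the running example of \cite{BCD}, there is no cutoff. For every fixed $t>0$,
\[
\ddisc\big(\lfloor tn^2/4\rfloor\big)\longrightarrow1-\prod_{j\ge1}(1-e^{-jt}).
\]

\subsection{Proofs of the profile and of the cutoff criterion}\label{sec:cons}

We record three elementary bounds. If $u(t)\le K$, then H\"older's inequality gives
\begin{equation}\label{eq:holder}
\sum_iq_i(t)^{1-\varepsilon}\le Kn^{\varepsilon},\qquad 0\le\varepsilon\le1.
\end{equation}
Put $\varepsilon_n=n^{-1/3}$. Treating the terms with $q_i(t)<n^{-3}$ separately, we also get
\begin{equation}\label{eq:cont}
\sum_i\big(q_i(t)^{1-\varepsilon_n}-q_i(t)^{1+\varepsilon_n}\big)\le K(n^{3\varepsilon_n}-n^{-3\varepsilon_n})+n^{-2+3\varepsilon_n}=o(1).
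\end{equation}
Finally, for all $t$,
\begin{equation}\label{eq:Dbounds}
\max\Big\{1-\frac6{u(t)},\ \Big(1-\frac1n\Big)e^{-\tmin t}\Big\}\le D(t)\le u(t).
\end{equation}
For the first lower bound, apply Chebyshev's and Markov's inequalities to the event that there are at least $u(t)/2$ successes. The second uses one coordinate, and the upper bound is a union bound.

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Suppose first that $u(t)\le K$. The density of $\sigma^*_t$ with respect to $\pi$ depends only on the set of fixed points. Its distance to $\pi$ is therefore the distance between the two laws of this set. For a uniform permutation of $n-O(1)$ points, the set of fixed points is within $o(1)$ of a $\Ber(1/n)$ subset: both sets are exchangeable, and both sizes converge to $\Poi(1)$. Since $|U_t^*|$ is tight, Theorem~\ref{thm:clock} gives $d(t)=D(t)+o(1)$.

Now let $t=2m/\Theta$, still with $u(t)\le K$. Jensen's inequality gives $m\ge\frac n2\log(n/K)$. With high probability at least $m$ steps occur by time $(1+\varepsilon_n)t$, so $\ddisc(m)\ge d((1+\varepsilon_n)t)-o(1)$.

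For the converse we use a theorem of Hermon and Peres \cite{HP}. There is a universal function $\psi(r)$, tending to $0$ as $r\to\infty$, such that every finite irreducible reversible kernel $P$ with stationary law $\pi$ satisfies
\[
\max_x\dTV\big(\tfrac12(P^m+P^{m+1})(x,\cdot),\pi\big)\le\max_x\dTV\big(e^{s(P-I)}(x,\cdot),\pi\big)+\psi(r)
\]
whenever $s\ge2$, $r\ge1$ and $m\ge s+r\sqrt s$. We take $s=(1-\varepsilon_n)m$ and $r=n^{1/6}$. Our chain holds with probability $h=\sum_i\theta_i^2/\Theta^2\ge1/n$. The numbers of actual swaps in $m$ and $m+1$ steps are binomial, and their laws differ by $O(1/\sqrt{mh})=o(1)$ in total variation. So the averaging can be dropped, and $\ddisc(m)\le d((1-\varepsilon_n)t)+o(1)$. By \eqref{eq:holder}, \eqref{eq:cont} and the continuous-time case, $\ddisc(m)=D(t)+o(1)$.

At the first time, or the first step, at which $u\le K$, we have $u\ge e^{-2}K$. By \eqref{eq:Dbounds} and the monotonicity of $d$ and $\ddisc$, all the distances in the statement are at least $1-6e^2/K-o(1)$ at earlier times. Letting $K\to\infty$ finishes the proof.
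\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cutoff}]
We have $u(t+s/\tmin)\le e^{-s}u(t)$. Together with \eqref{eq:Dbounds} and Theorem~\ref{thm:profile}, this gives the two inequalities, and hence cutoff when $\tmin t_*\to\infty$. If $\tmin t_*\le c$ along a subsequence, put $t_1=t_*+1/\tmin$. Then $d(t_1)\le e^{-1}+o(1)$ and $d(2t_1)\ge e^{-2c-2}-o(1)$, which rules out cutoff. The same argument applies to $\ddisc$.
\end{proof}

\section{Uniformity when every position has been touched}\label{sec:touched}

Rescaling the weights, we take $t=1$ from now on, and write $\sigma=\sigma_1$, $U=U_1$, $q_i=e^{-\theta_i}$ and $N=\log n$. We fix $K$, assume $\sum_iq_i\le K$, and take $n$ large in terms of $K$. Then
\begin{equation}\label{eq:basic}
\Theta\ge n\log(n/K)\ge0.9\,nN,\qquad\#\{i:\theta_i\le cN\}\le Kn^c.
\end{equation}
The letter $C$ denotes absolute constants, and $C_K$ constants that depend only on $K$. Both may change from line to line.

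\subsection{Statement and preliminary estimates}

\begin{prop}\label{prop:touched}
If $n\to\infty$ and $\tmin\to\infty$, then
$\big\|\PP(\sigma\in\cdot\,,\,U=\emptyset)-\PP(U=\emptyset)\,\pi\big\|_1\to0$.
\end{prop}

We prove this by an $L^2$ estimate. Some restriction on $U$ is essential for such an estimate, since one untouched position already multiplies the density by $n$. The positions that may stay untouched lie in
\[
M:=\{i:\theta_i\le3N\}.
\]
Call a set $B\subset M$ \textbf{small} if $|B|\le n/400$.

\begin{lem}\label{lem:untouched}
The following estimates hold.
\begin{enumerate}
\item[(a)] $\PP(U\not\subset M)=o(1)$ and $\EE|U|=\sum_iq_i+o(1)$.
\item[(b)] For $I\subset M$, the sum of $\PP(B\subset U)$ over all small $B\supset I$ is at most $C_Ke^{-0.98\,\theta(I)}$.
\item[(c)] The sum of $\PP(B\subset U)$ over all $B\subset M$ that are not small is at most $n^{-n/1000}$.
\end{enumerate}
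\end{lem}

\begin{proof}
Adding the rates of the pairs that meet $B$, we find
\begin{equation}\label{eq:PB}
\PP(B\subset U)=\exp\Big(-\theta(B)+\frac{\theta(B)^2+\sum_{i\in B}\theta_i^2}{2\Theta}\Big).
\end{equation}
For $i\in M$ this is $q_i(1+o(1))$. A position $i\notin M$ is touched at rate at least $\frac12\min(\theta_i,\Theta-\theta_i)\ge\frac32N$, where we applied Jensen's inequality to the other $n-1$ weights. This proves (a).

For $B\subset M$, \eqref{eq:basic} gives $\theta(B)/\Theta\le4|B|/n$. Let $B=I\sqcup B'$ be small, with $|B'|=j$. Since $\theta(B)^2\le\theta(B')^2+2\theta(I)\theta(B)$,
\[
\PP(B\subset U)\le e^{-0.98\,\theta(I)}\prod_{i\in B'}q_i^{1-4j/n}.
\]
The function $(\log x)/x$ decreases on $[8,n]$, so $n^{4j/n}\le\sqrt{8j}$ for $1\le j\le n/8$. By \eqref{eq:holder}, the sum of the products over all $B'$ is at most $1+\sum_{j\ge1}(K\sqrt{8j})^j/j!<\infty$. This proves (b).

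For any $B\subset M$, \eqref{eq:PB} is at most $e^{-0.45\,\theta(B)}$. By \eqref{eq:holder}, the sets of size $j>n/400$ contribute at most $(Kn^{0.55})^j/j!\le(400eKn^{-0.45})^j$. Summing over $j$ gives (c).
\end{proof}

By (a), it suffices to prove Proposition~\ref{prop:touched} for the measure
\[
\nu:=\PP(\sigma\in\cdot\,,\,U\cap M=\emptyset).
\]
For a partition $\alpha$ of $n$, let $\alpha'$ be its conjugate and $\rho_\alpha$ the corresponding irreducible orthogonal representation, of dimension $d_\alpha$. Put $\hat\mu(\alpha)=\sum_\tau\mu(\tau)\rho_\alpha(\tau)$. As in \cite{DS}, the Cauchy--Schwarz inequality and Plancherel's formula give, for every measure $\mu$ on $\mathcal S_n$,
\begin{equation}\label{eq:ubl}
\|\mu-\mu(\mathcal S_n)\pi\|_1^2\le\sum_{\alpha\ne(n)}d_\alpha\|\hat\mu(\alpha)\|_{\HS}^2.
\end{equation}
We refer to \cite{Diaconis} for the standard facts about $\mathcal S_n$ used below. Set $\delta=10^{-4}$. The main work concerns partitions with $\alpha_1\ge(1-\delta)n$, and the bounds will involve
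\[
\gamma:=0.9N,\qquad a_i:=e^{-0.7\min(\theta_i,\gamma)},\qquad\bar a:=\frac1n\sum_ia_i,\qquad A_i:=a_i+\bar a.
\]
Under the assumptions of Proposition~\ref{prop:touched},
\begin{equation}\label{eq:v}
v:=\sum_iA_i^2\le4\sum_ia_i^2\le4Ke^{-0.4\tmin}+4n^{-0.26}\longrightarrow0.
\end{equation}

\subsection{An estimate for one card}

Fix a small set $B$. Conditioning on $B\subset U$ suppresses the swaps that meet $B$. What remains is the shuffle with nonnegative weights
\[
w_i:=\big(1-\theta(B)/\Theta\big)\,\theta_i\,\one_{\{i\notin B\}},\qquad W:=\sum_iw_i.
\]
Off $B$ we have $0.99\,\theta_i\le w_i\le\theta_i$. By \eqref{eq:basic}, at most $n/300$ positions have $w_i<\gamma$. Define
\[
\eta:=\frac{\gamma n}{100W}\le\frac1{99},\qquad\lambda_i:=(1-\eta)w_i,\qquad b_j:=|w_j-\gamma|,\qquad
L(i,j):=\frac{w_ib_j}W-\lambda_i\one_{\{i=j\}},
\]
and write $e^{sL}(i,j)=e^{-\lambda_is}\one_{\{i=j\}}+\kappa_s(i,j)$, where $\kappa_s\ge0$. Roughly, $L$ describes one card after a multiple of the uniform law has been subtracted from its jump distribution.

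\begin{lem}\label{lem:one}
For $i\notin B$ and $j\in V$, we have $\kappa_1(i,j)\le\dfrac Cn\big(A_i+A_j+\one_{\{j\in B\}}\big)$.
\end{lem}

\begin{proof}
Let $e_z(s)=e^{-\lambda_zs}$ for $s\ge0$, and $g=\sum_{z\notin B}(w_zb_z/W)e_z$. Expanding $e^{sL}$ over the sequence of intermediate positions gives
\begin{equation}\label{eq:renewal}
\kappa_1(i,j)=\frac{w_ib_j}W\,(e_i*\mathcal R*e_j)(1),\qquad\mathcal R:=\delta_0+\sum_{\ell\ge1}g^{*\ell}(s)\,ds,
\end{equation}
where $\delta_0$ is the unit mass at $0$.

\step{Step 1: The tail of $\mathcal R$.}
Fix $0<c\le\gamma$ and put $c'=0.8c/(1-\eta)\le0.81c$. For $w_z\ge c$, let
\[
g_z:=\frac{w_zb_z}W\int_0^\infty e^{0.8cs}e_z(s)\,ds=\frac1{(1-\eta)W}\cdot\frac{w_zb_z}{w_z-c'}.
\]
The last fraction is at most $w_z-0.19\gamma$ if $w_z\ge\gamma$, and at most $5.3\gamma$ if $c\le w_z<\gamma$. Hence $(1-\eta)W\sum_{w_z\ge c}g_z\le W-0.17\gamma n$. Since $\eta W=0.01\gamma n$, we obtain
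\[
\sum_{\ell\ge0}\Big(\sum_{w_z\ge c}g_z\Big)^\ell\le\frac{7W}{\gamma n}.
\]
We bound the tail of $\mathcal R$ by the exponential Markov inequality. For sequences in which all weights are at least $\gamma$, take $c=\gamma$. Split any other sequence at a position $z$ of smallest weight, take $c=w_z$, and use $g_z\le6\gamma/W$. This yields
\[
\mathcal R([s,\infty))\le\frac{7W}{\gamma n}\Big(e^{-0.8\gamma s}+\frac{42}n\sum_{0<w_z<\gamma}e^{-0.8w_zs}\Big).
\]
In particular,
\begin{equation}\label{eq:tail}
\mathcal R([0,\infty))\le\frac{CW}{\gamma n},\qquad\mathcal R([0.9,\infty))\le\frac{CW}{\gamma n}\,\bar a.
\end{equation}
For $j\in B$ we have $e_j=1$ and $b_j=\gamma$, so the lemma follows from the first of these bounds.

\step{Step 2: From the tail to a pointwise bound.}
Let $j\notin B$ and $y=(\sqrt{w_zb_z/W})_{z\notin B}$. Then
\[
\sum_{\ell\ge1}g^{*\ell}(s)=\big\langle y,e^{s(yy^{\mathsf T}-\operatorname{diag}\lambda)}y\big\rangle.
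\]
By the spectral theorem and the finiteness of $\mathcal R$, we can write $\mathcal R=\int\operatorname{Exp}(\zeta)\,m(d\zeta)$ for a positive measure $m$ on $(0,\infty]$, where $\operatorname{Exp}(\infty)=\delta_0$.

Consider three independent exponential clocks with rates $\lambda_i,\lambda_j,\zeta$. Let $\xi$ be the smallest rate and $Y$ the sum of the other two clocks. The density at $1$ of the sum of all three is
\[
\EE\big[\xi e^{-\xi(1-Y)};Y\le1\big]\le\xi e^{-0.9\xi}\,\EE e^{0.9\xi Y}\le100\,\xi e^{-0.9\xi}.
\]
Moreover,
\[
\frac{b_j}{w_j}\,\xi e^{-0.9\xi}\le\gamma e^{-0.9\min(\xi,\gamma)}\le\gamma\,(a_i+a_j+e^{-0.9\zeta}).
\]
For the first inequality, use $b_j\le\gamma$ and $\xi\le w_j$ if $w_j<\gamma$. Otherwise use $b_j\le w_j$ and the fact that $xe^{-0.9x}$ decreases on $[\gamma,\infty)$. Now \eqref{eq:renewal} gives
\[
\kappa_1(i,j)\le\frac{C\gamma}W\int(a_i+a_j+e^{-0.9\zeta})\,m(d\zeta),
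\]
and \eqref{eq:tail} bounds this by $C(a_i+a_j+\bar a)/n$.
\end{proof}

\subsection{Degenerate functions of $k$ cards}

Let $V_k$ be the set of $k$-tuples of distinct positions, and write $\{x\}$ for the set of entries of $x\in V_k$. Let $\mathcal H_k\subset\ell^2(V_k)$ be the space of \textbf{degenerate} functions, those whose sum over any one coordinate vanishes when the others are fixed. It is the top component of Hoeffding's decomposition. We write $\per Q[S,S']$ for the permanent of the submatrix of $Q$ with rows $S$ and columns $S'$.

\begin{lem}\label{lem:many}
Let $1\le k\le\delta n$, let $B$ be small, and let $x\in V_k$ be such that $S=\{x\}$ is disjoint from $B$. There are numbers $G_B(x,y)\ge0$ such that, for all $h\in\mathcal H_k$,
\[
\Big|\EE\big[h(\sigma x)\one_{\{U\cap M\cap S=\emptyset\}}\,\big|\,B\subset U\big]\Big|\le\sum_{y\in V_k}G_B(x,y)|h(y)|,
\]
and such that $\sum_{\{y\}=S'}G_B(x,y)\le\per Q_B[S,S']$ for every $k$-set $S'$. Here
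\[
Q_B(i,j):=C\sqrt{k/n}\,A_i\one_{\{i=j\}}+\frac Cn\big(A_i+A_j+\one_{\{j\in B\}}\big).
\]
\end{lem}

The proof compares the cards with independent particles through product test functions, in the spirit of Liggett's inequality for symmetric exclusion \cite[Chapter VIII]{Liggett}.

\begin{proof}
We work with the shuffle with weights $w$.

\step{Step 1: Subtracting the uniform law.}
For $z\in V_k$ and $J\subset\{z\}\cap M$, let
\[
H_s(z,J):=\EE\big[h(\sigma_sz);\ J\cap U_s=\emptyset\big].
\]
Put $T=\{z\}$. Conditioning on the first swap gives
\[
\partial_sH_s(z,J)=\sum_{i<j}\frac{w_iw_j}W\big[H_s((ij)z,J\setminus\{i,j\})-H_s(z,J)\big],
\]
and only pairs meeting $T$ contribute. Since $\sigma_s$ is a bijection and $h$ is degenerate, for each $i\in T$ we have
\[
H_s(z,J\setminus\{i\})+\sum_{j\notin T}H_s((ij)z,J\setminus\{i\})=0.
\]
We subtract $\gamma w_i/W$ times this identity from the differential equation, for every $i\in T$. Compare the resulting linear system with the operator
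\begin{align*}
\mathcal Q\Phi(z,J):={}&\sum_{i\in T}\sum_{j\notin T}\frac{w_i}W\big[b_j\Phi((ij)z,J\setminus\{i\})-w_j\Phi(z,J)\big]
+\sum_{i\in T}\frac{\gamma w_i}W\,\Phi(z,J\setminus\{i\})\\
&+\sum_{\{i,j\}\subset T}\frac{w_iw_j}W\big[\Phi((ij)z,J\setminus\{i,j\})-\Phi(z,J)\big].
\end{align*}
The entries of $\mathcal Q$ dominate the diagonal entries of that system and the absolute values of its off-diagonal entries. Hence $|H_s|\le e^{s\mathcal Q}|H_0|$. As $H_0(z,J)=h(z)\one_{\{J=\emptyset\}}$, the first claim holds with
\[
G_B(x,y):=e^{\mathcal Q}\big((x,S\cap M),(y,\emptyset)\big).
\]

\step{Step 2: A product supersolution.}
Let $R=\sqrt{n/(700k)}\ge1$. For $f:V\to(0,\infty)$, define
\[
\varphi_s:=e^{sL}f,\qquad\psi_s(i):=R^{-1}e^{-\lambda_is}f(i)+(\kappa_sf)(i).
\]
Then $\varphi_s/R\le\psi_s\le\varphi_s$. Let $\chi_s(i)$ equal $\psi_s(i)$ for $i\in J$ and $\varphi_s(i)$ otherwise. In both cases
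\[
\partial_s\chi_s(i)=-\lambda_i\chi_s(i)+\frac{w_i}W\sum_{j\in V}b_j\varphi_s(j).
\]
Set $\Phi_s(z,J)=\prod_{i\in T}\chi_s(i)$. Omitting the subscript $s$, we compute
\begin{align*}
W\,\frac{\partial_s\Phi-\mathcal Q\Phi}{\Phi}={}&\eta Ww(T)-w(T)^2+\sum_{i,j\in T}w_ib_j\frac{\varphi(j)}{\chi(i)}\\
&-\gamma\sum_{i\in T}w_i\frac{\varphi(i)}{\chi(i)}-\sum_{\{i,j\}\subset T}w_iw_j\Big(\frac{\varphi(i)\varphi(j)}{\chi(i)\chi(j)}-1\Big).
\end{align*}
Both $w_i$ and $b_i$ are at least $(w_i-\gamma)_+$, and $\chi\le\varphi$. By the Cauchy--Schwarz inequality, the first sum is at least
\[
\Big(\sum_{i\in T}(w_i-\gamma)_+\Big)^2\ge w(T)^2-2\gamma k\,w(T).
\]
The second sum is at most $Rw(T)$. In the third sum only pairs meeting $J$ contribute, and $w(J)\le3Nk\le4\gamma k$ because $J\subset M$. So this sum is at most $4\gamma kR^2w(T)$. Altogether the right-hand side is at least $w(T)(\eta W-7\gamma kR^2)=0$.

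The off-diagonal entries of $\mathcal Q$ are nonnegative, so $\partial_s\Phi\ge\mathcal Q\Phi$ implies $e^{\mathcal Q}\Phi_0\le\Phi_1$. We evaluate this at $(x,S\cap M)$. For $i\in S\cap M$ we have $R^{-1}e^{-\lambda_i}\le C\sqrt{k/n}\,a_i$, and for $i\in S\setminus M$ we have $e^{-\lambda_i}\le n^{-2}\le n^{-1/2}a_i$. With Lemma~\ref{lem:one}, we conclude that
\begin{equation}\label{eq:gen}
\sum_{y\in V_k}G_B(x,y)\prod_{j\in\{y\}}f(j)\le\prod_{i\in S}(Q_Bf)(i).
\end{equation}
By continuity this holds for all $f\ge0$.

\step{Step 3: Extracting a coefficient.}
We use the usual comparison between capacity and permanent; see \cite{Gurvits}. By Sinkhorn's theorem \cite{Sinkhorn}, there are positive numbers $(c_i)_{i\in S}$ and $(f(j))_{j\in S'}$ such that the matrix $(c_iQ_B(i,j)f(j))$ is doubly stochastic. Its permanent is at least $k!/k^k\ge e^{-k}$ by the Egorychev--Falikman theorem \cite{Egorychev,Falikman}. Extending $f$ by zero in \eqref{eq:gen}, we get
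\[
\sum_{\{y\}=S'}G_B(x,y)\le\prod_{i\in S}c_i^{-1}\prod_{j\in S'}f(j)^{-1}\le e^k\per Q_B[S,S'].
\]
The factor $e^k$ is absorbed by enlarging $C$ in the definition of $Q_B$.
\end{proof}

\begin{lem}\label{lem:low}
For $1\le k\le\delta n$,
\[
\sum_{\alpha:\,\alpha_1=n-k}d_\alpha\|\hat\nu(\alpha)\|_{\HS}^2\le C_K(Cv)^k+2n^{3k-n/500}.
\]
\end{lem}

\begin{proof}
Let $\bar\alpha$ be $\alpha$ without its first row. By Young's rule, a partition with $\alpha_1=n-k$ occurs $d_{\bar\alpha}$ times in $\ell^2(V_k)$ and does not occur in $\ell^2(V_{k-1})$. All its copies therefore lie in $\mathcal H_k$. Also $d_\alpha\le\binom nkd_{\bar\alpha}$. So the left-hand side is at most $\binom nk$ times the squared Hilbert--Schmidt norm on $\mathcal H_k$ of the operator
\[
\mathcal Th(x):=\EE[h(\sigma x);\,U\cap M=\emptyset].
\]
This squared norm equals $\sum_x\sup|\mathcal Th(x)|^2$, the supremum being over unit vectors $h\in\mathcal H_k$.

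Let $S=\{x\}$. By inclusion--exclusion,
\[
\mathcal Th(x)=\sum_{B\subset M\setminus S}(-1)^{|B|}\,\PP(B\subset U)\,\EE\big[h(\sigma x)\one_{\{U\cap M\cap S=\emptyset\}}\,\big|\,B\subset U\big].
\]
Let $G(x,y)$ be the sum of $\PP(B\subset U)G_B(x,y)$ over small $B\subset M\setminus S$. Lemmas~\ref{lem:many} and~\ref{lem:untouched}(c) give
\[
|\mathcal Th(x)|\le\sum_y\big(G(x,y)+n^{-n/1000}\big)|h(y)|.
\]
Expand $\per Q_B[S,S']$ according to the set $I$ of columns in which the term $\one_{\{j\in B\}}$ is selected. By Lemma~\ref{lem:untouched}(b), summing over $B$ replaces $\prod_{j\in I}\one_{\{j\in B\}}$ by at most $C_K\prod_{j\in I}A_j$. Hence
\[
\sum_{\{y\}=S'}G(x,y)\le C_K2^k\per Q_\emptyset[S,S'].
\]
Since $\binom nkk!\le n^k$, the left-hand side in the lemma is at most
\begin{equation}\label{eq:persum}
C_K(4n)^k\sum_{|S|=|S'|=k}\big(\per Q_\emptyset[S,S']\big)^2+2n^{3k-n/500}.
\end{equation}

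Write $Q_\emptyset=\Delta+Q$, where $\Delta$ is the diagonal term with the factor $\sqrt{k/n}$. Then $\|\Delta\|_{\HS}^2\le Ckv/n$ and $\|Q\|^2_{\HS}\le Cv/n$, and
\[
\per Q_\emptyset[S,S']=\sum_{I\subset S\cap S'}\ \prod_{i\in I}\Delta(i,i)\ \per Q[S\setminus I,S'\setminus I].
\]
Applying Cauchy--Schwarz to the $m!$ terms of a permanent shows that $\sum_{|S|=|S'|=m}(\per Q[S,S'])^2\le\|Q\|_{\HS}^{2m}$. Applying it also to the sum over $I$, we bound the sum in \eqref{eq:persum} by
\[
2^k\sum_{j=0}^k\frac1{j!}\Big(\frac{Ckv}n\Big)^j\Big(\frac{Cv}n\Big)^{k-j}\le\Big(\frac{2eCv}n\Big)^k.\qedhere
\]
\end{proof}

\subsection{The remaining representations}

For the other partitions we extract steps in which one hand is uniform, as in the semi-random shuffles of \cite{MPS}. We need two classical facts \cite{DS,FOW,Diaconis}. Let $X\subset V$ and $i\notin X$.
\begin{itemize}
\item The eigenvalues of $\sum_{j\in X}\rho_\alpha(ij)$ are contents of boxes of $\alpha$, so they lie in $[1-\alpha'_1,\alpha_1-1]$.
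\item The eigenvalues of $2\sum_{\{j,l\}\subset X}\rho_\alpha(jl)$ have the form $\sum_r\beta_r^2-\sum_r(\beta'_r)^2$ for diagrams $\beta\subset\alpha$.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:touched}]
Let $F=\{i:\theta_i\ge0.95N\}$, so that $|F|=n-o(n)$. Each hand can be generated as follows: with probability $p=0.95N|F|/\Theta$ it is declared \emph{uniform} and drawn uniformly from $F$, and otherwise it is drawn from a residual law. Let $Z\sim\Poi(\Theta/2)$ be the number of steps, and define
\[
\mathcal G:=\{2Z\ge0.95\,\Theta\},\qquad\mu:=\PP(\sigma\in\cdot\,,\,U\cap M=\emptyset,\,\mathcal G).
\]
A Chernoff bound gives $\PP(\mathcal G^c)\le e^{-\Theta/1600}\le n^{-n/2000}$. It is thus enough to show that the right-hand side of \eqref{eq:ubl} tends to zero for this $\mu$.

The partitions with $\alpha_1\ge(1-\delta)n$ all occur in $\ell^2(V_{\lfloor\delta n\rfloor})$. Their squared dimensions therefore sum to at most $n^{2\delta n}$, and the same holds for their conjugates. Since $n^{2\delta n}\PP(\mathcal G^c)^2\to0$, we may replace $\mu$ by $\nu$ in the first two cases below.

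\step{Case 1: $(1-\delta)n\le\alpha_1<n$.}
The total contribution tends to zero by Lemma~\ref{lem:low} and \eqref{eq:v}.

\medskip
In the other cases we use
\[
\one_{\{U\cap M=\emptyset\}}=\sum_{B\subset M}(-1)^{|B|}\one_{\{B\subset U\}},
\]
a sum of at most $2^n$ terms. Fix $B$, and consider the average of $\rho_\alpha$ over one step, restricted to the event that the step does not touch $B$. If both hands are uniform, this operator is
\[
|F|^{-2}\Big(|F|\,\mathrm{Id}+2\sum_{\{j,l\}\subset F\setminus B}\rho_\alpha(jl)\Big).
\]
If one hand is uniform and the other is at $i\notin B$, it is $|F|^{-1}\sum_{j\in F\setminus B}\rho_\alpha(ij)$, where $(ii)$ is the identity. If the other hand is at $i\in B$, it is $|F|^{-1}\one_{\{i\in F\}}\mathrm{Id}$. If neither hand is uniform, it is a self-adjoint contraction.

\step{Case 2: $\alpha'_1\ge(1-\delta)n$.}
Here $\alpha_1\le\delta n+1$, so the operators with a uniform hand have all their eigenvalues below $1/2$. The fully averaged one-step operator $T_B$ then satisfies $T_B\le(1-p/2)\mathrm{Id}$. Hence
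\[
\big\|\EE[\rho_\alpha(\sigma);B\subset U]\big\|_{\mathrm{op}}=\big\|e^{-\frac\Theta2(\mathrm{Id}-T_B)}\big\|_{\mathrm{op}}\le e^{-\Theta p/4}\le n^{-n/5}.
\]
The total contribution is at most $4^nn^{2\delta n-2n/5}\to0$.

\step{Case 3: $\max(\alpha_1,\alpha'_1)=(1-x)n$ with $x>\delta$.}
Let $r^2=|F|^{-2}\big(n+\max\{\sum_i\alpha_i^2,\sum_i(\alpha'_i)^2\}\big)$. A step with $j\in\{0,1,2\}$ uniform hands has operator norm at most $r^j$. The maximum in the definition of $r$ is at most $((1-x)^2+x^2)n^2$ if $x\le1/2$, and at most $(1-x)n^2$ if $x\ge1/2$. In both ranges,
\[
1-r\ge(2-\sqrt2)x-o(1)\ge0.58x.
\]
Given $Z$, the number of uniform hands is binomial with parameters $2Z$ and $p$. Therefore
\[
\big\|\EE[\rho_\alpha(\sigma);B\subset U,\,\mathcal G]\big\|_{\mathrm{op}}\le\EE\big[(1-p(1-r))^{2Z};\mathcal G\big]\le e^{-0.95\,\Theta p(1-r)}\le n^{-0.52xn}.
\]
Moreover $d_\alpha^2\le\binom n{xn}^2(xn)!\le4^nn^{xn}$, and there are at most $2^n$ partitions. The total contribution is at most $32^nn^{-0.04\delta n}\to0$.
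\end{proof}

\section{Proof of the clock approximation}\label{sec:proof}

Proposition~\ref{prop:touched} excludes positions that are touched only a bounded number of times. We now recover these, using the randomness of the times at which their clocks ring.

\begin{proof}[Proof of Theorem~\ref{thm:clock}]
Take $t=1$ and any sequence of weights with $\sum_iq_i\le K$. Given $U$, let $\tilde\sigma$ be uniform among the permutations fixing every point of $U$. In the first two steps we prove that
\begin{equation}\label{eq:cond}
\dTV\big((U,\sigma),(U,\tilde\sigma)\big)\longrightarrow0.
\end{equation}

\step{Step 1: The case $\tmin\to\infty$.}
Fix $m$, and let $B\subset M$ have at most $m$ elements. Given $B\subset U$, the process on $V\setminus B$ is the shuffle with weights $(1-\theta(B)/\Theta)\theta_i$. By \eqref{eq:holder}, Proposition~\ref{prop:touched} applies to it with $2K$ in place of $K$. It applies uniformly in $B$, since it holds along every sequence of weights. So the event $U=B$ contributes $o(1)\,\PP(B\subset U)$ to \eqref{eq:cond}. These contributions sum to $o(1)$ by Lemma~\ref{lem:untouched}(b). All other values of $U$ have total probability at most $K/m+o(1)$ by Lemma~\ref{lem:untouched}(a). Now let $m\to\infty$.

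\step{Step 2: Inserting the slowest positions.}
Fix $\varepsilon>0$. By Step 1, there is $\Lambda\ge2$ with the following property: the distance in \eqref{eq:cond} is at most $\varepsilon$ for all sufficiently large decks with $u(1)\le2K$ and smallest weight at least $\Lambda/2$. Let
\[
Y=\{i:\theta_i\le\Lambda\},\qquad V'=V\setminus Y,\qquad n'=|V'|.
\]
Then $|Y|\le Ke^\Lambda$. A swap within $Y$ occurs with probability $o(1)$, and we suppress such swaps.

The swaps within $V'$ form a shuffle $(\sigma'_s)$ with weights $w_i=(1-\theta(Y)/\Theta)\theta_i$ and total weight $W$, to which the above property applies. Let $U'$ be its untouched set at time $1$. Independently, each $y\in Y$ has a Poisson clock of rate at most $\Lambda$. At each ring, $y$ is swapped with a position of $V'$ drawn from $w/W$. If this position is $j$ and the time is $s$, we call $(\sigma'_s)^{-1}(j)$ the \emph{label} of the ring.

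We claim that the labels are asymptotically independent, uniform on $V'$, and independent of $(\sigma'_s)$. Cut $[0,1]$ into $r$ equal intervals. Except with probability at most $(\Lambda|Y|)^2/r$, no interval contains two rings. Condition on which clocks ring in which intervals, and on the whole path $(\sigma'_s)$. The ring times are independent and uniform in their intervals. So the labels are independent, and the one in the interval $I$ equals $x$ with probability
\[
p_x=r\int_I\frac{w_{\sigma'_s(x)}}W\,ds.
\]
Let $(X_s)$ be the walk of one card on $V'$, started from the uniform law, and let $f(x)=n'w_x/W-1$. The generator of this walk maps $g(x)=-1/w_x$ to $-f$. By reversibility,
\[
\Big(\EE\sum_x\Big|p_x-\frac1{n'}\Big|\Big)^2\le\EE\Big(r\int_If(X_s)\,ds\Big)^2\le\frac{2r}{n'}\sum_xf(x)g(x)\le\frac{2r}{n'}\sum_x\frac1{w_x}.
\]
This tends to zero, because $w_x\ge1$ for all $x$ and $w_x\ge N/2$ for all but $2K\sqrt n$ of them. Letting $n\to\infty$ and then $r\to\infty$ proves the claim in total variation, jointly with the order in which the clocks ring.

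Since $|U'|$ is tight, we may now assume the following, at a cost of $\varepsilon+o(1)$. Given $U'$ and the order of the rings, $\sigma'_1$ is uniform on the permutations of $V'\setminus U'$, and the labels form an independent uniform sample without replacement from $V'\setminus U'$. Let $Y_1\subset Y$ be the set of clocks that ring, and let $\ell^y_1,\dots,\ell^y_{m_y}$ be the successive labels of $y\in Y_1$. Following the cards, we see that $U=U'\cup(Y\setminus Y_1)$ and
\[
\sigma=\sigma'_1\circ\prod_{y\in Y_1}\big(y\ \ \ell_1^y\ \cdots\ \ell^y_{m_y}\big).
\]
Given the labels, $\sigma$ is therefore uniform among the permutations that fix $U$ pointwise and send $\ell^y_{m_y}$ to $y$ for every $y\in Y_1$. Averaging over the labels, $\sigma$ has the law of $\tilde\sigma$ conditioned on $\tilde\sigma(Y_1)\cap Y_1=\emptyset$. This event has probability $1-o(1)$. As $\varepsilon$ is arbitrary, \eqref{eq:cond} follows.

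\step{Step 3: The exponential representation.}
It remains to couple $U$ with $U^*_1$. By time $1$, the shuffle has used the first $2Z$ terms of an i.i.d.\ sequence of draws, where $Z\sim\Poi(\Theta/2)$. Attach these draws, in order, to the points of an independent Poisson process of rate $\Theta$, and let $E_i$ be the first point carrying the draw $i$. By Poisson thinning, the $E_i$ are independent exponential variables with rates $\theta_i$.

With high probability, the point with index $2Z$ lies in $[1-\varepsilon_n,1+\varepsilon_n]$ and, by \eqref{eq:cont}, no $E_i$ does. On this event, $U_1^*$ is the set of positions that were never drawn. That set is always contained in $U$, and its expected size is
\[
\sum_ie^{-\theta_i+\theta_i^2/(2\Theta)}\ge\sum_iq_i=\EE|U|-o(1),
\]
by Lemma~\ref{lem:untouched}(a). Hence $U=U^*_1$ with high probability, which together with \eqref{eq:cond} proves the theorem.
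\end{proof}

\section{Comments and open questions}\label{sec:final}

\subsection{Rates of convergence}

The errors in Theorems~\ref{thm:clock} and~\ref{thm:profile} are uniform in the weights, but our proof gives no useful rate. It would be interesting to find the true rate and the worst weights.

\subsection{Hitting times}

Theorem~\ref{thm:clock} concerns deterministic times. The hitting time theorems of \cite{JS,JN} cannot extend to all weights. If one position is much slower than the rest, it is touched last with high probability, and at that moment its card lands on a position drawn according to the weights. This suggests the following question.
\begin{quote}
For which weights is the deck asymptotically uniform at the first time when $U_t=\emptyset$?
\end{quote}

\subsection{Two different hands}

Lemmas~\ref{lem:one} and~\ref{lem:many} use the product form of the rates. They do not cover hands that draw from two different laws.
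\begin{quote}
Does the clock approximation still hold for such hands, with $\theta_i$ the total rate at which position $i$ is drawn?
\end{quote}

\end{document}
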